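\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\renewcommand{\d}{\mathrm d}
\newcommand{\I}{\mathrm i}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathcal C}
\newcommand{\V}{\mathcal V}
\newcommand{\F}{\mathcal F}
\renewcommand{\O}{\mathcal O}
\renewcommand{\P}{\mathbf P}
\newcommand{\E}{\mathbf E}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Ai}{\operatorname{Ai}}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title{Tracy--Widom limit of Macdonald measures}
\author{Claude}
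\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Macdonald measures are random partitions with two parameters $q,t\in[0,1)$.
They contain the Schur, Hall--Littlewood and $q$-Whittaker measures as special cases.
We prove that the largest part has GUE Tracy--Widom fluctuations for every pair $(q,t)$.
The variables of the measure are arbitrary, subject to one condition which excludes outliers.
Both $q$ and $t$ may tend to $1$, and our condition on the speed of $q$ is optimal for the centering that we use.

\noindent{\bf MSC classes:} 60K35, 60B20, 05E05
\end{abstract}

\section{Introduction}

Under the Schur measure \cite{Ok01}, the weight of a partition is a product of two Schur functions.
The largest part describes longest increasing subsequences, last passage times and particle positions in TASEP.
The parts form a determinantal point process, and the largest one has GUE Tracy--Widom fluctuations \cite{BDJ99,Jo00,TW94}.

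Replacing the Schur functions by Macdonald functions with parameters $(q,t)$ gives the Macdonald measure.
Since the work of Borodin and Corwin \cite{BC14}, its degenerations have been a main source of solvable models in the Kardar--Parisi--Zhang class.
The diagonal $q=t$ is the Schur case.
For $t=0$, the extreme parts are particle positions in $q$-TASEP and $q$-PushTASEP, and Tracy--Widom limits were proved in \cite{FV15,Ba15,Ve22}, see also \cite{IMS22}.
For $q=0$, the number of parts was studied in \cite{Di18}, and the largest part at the Pfaffian point $t=-1$ in \cite{TW04}.
The limit $q\to1$ with $t=q^{\beta/2}$ leads to discrete $\beta$-ensembles, whose edge is governed by the Tracy--Widom law of index $\beta$ under the assumptions of \cite{GH19}.
Global fluctuations in this regime were found in \cite{Ah20}.

The closest earlier work for general $(q,t)$ is \cite{BCGS16}, which gives a Fredholm determinant formula, and \cite{Bo18}.
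In the latter, Borodin matched an observable of the Macdonald measure with one of a Schur measure, and he used such matchings to transfer limit theorems.
The transfer needs a Schur measure with nonnegative weights.
For the number of parts, it has them.
For the largest part, each variable $\alpha$ contributes the factor $(t\alpha w;q)_\infty/(\alpha w;q)_\infty$ to the generating function of the Schur specialization.
Unless $t\in\{0,q,q^2,\dots\}$, this factor has a zero on the positive half-line, and it is not Schur positive.
To our knowledge, the fluctuations of the largest part have been open outside these exceptional values, even when all variables are equal.
We determine them on the whole square $[0,1)^2$.

Our method comes from Vet\H o's analysis of the $q$-Hahn TASEP \cite{Ve15}, where the exponent is built from the same ratios of $q$-Pochhammer symbols.
The idea there is to expand in the functions
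\begin{equation}\label{defg}
g(b,\phi)=\frac{b\sin\phi}{1+b^2-2b\cos\phi}
\end{equation}
and to compare the terms one by one, using the equations of the double critical point to balance the coefficients.
In \cite{Ve15} this proves steep descent along two circles.
The parameters have to be restricted there, partly because the circles must not meet the poles of a sine in the kernel.
The same obstacle appears for the Beta random walk \cite{OPR21}.
We apply the termwise comparison in a whole strip instead, and we obtain two inequalities with absolute constants (Lemma~\ref{lem:compare}).
They show that the level line of the exponent through the critical point is a Lipschitz graph over the angle.
Both contours can then run along this line, and no pole is ever crossed.
The first inequality resembles the monotonicity used by Biane \cite{Bi97} and Zhong \cite{Zh15} for free convolutions.

Section~\ref{s:results} defines the measure and states the results.
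Section~\ref{s:constants} studies the scaling constants and checks the assumptions in examples.
In Section~\ref{s:finite}, we derive a Fredholm determinant formula and reduce the main theorem to its asymptotics.
The asymptotic analysis is split into propositions in Section~\ref{s:analysis}.
The contours are constructed in Section~\ref{s:steep}, and the propositions are proved in Section~\ref{s:prop}.

\section{Model and main results}\label{s:results}

Let $q,t\in[0,1)$ and $(a;q)_\infty=\prod_{k\ge0}(1-aq^k)$.
For a partition $\lambda=(\lambda_1\ge\lambda_2\ge\dots)$, we write $\lambda'$ for its transpose and $P_\lambda,Q_\lambda$ for the Macdonald symmetric functions \cite[Chapter VI]{Ma95}.

Take two summable sequences of variables $\alpha_1^\pm\ge\alpha_2^\pm\ge\dots\ge0$ and two Plancherel parameters $\gamma^\pm\ge0$.
They define specializations $\rho^\pm$ of the algebra of symmetric functions, in which the power sums take the values
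\[p_1^\pm=\gamma^\pm+\sum_i\alpha_i^\pm,\qquad p_k^\pm=\sum_i(\alpha_i^\pm)^k\quad(k\ge2).\]
We always assume that $p_1^\pm>0$ and $\alpha_1^+\alpha_1^-<1$.
The \emph{Macdonald measure} is the probability measure
\begin{equation}\label{defMM}
\P(\lambda)=\frac{P_\lambda(\rho^+)Q_\lambda(\rho^-)}{\Pi},\qquad
\Pi=\exp\bigg(\sum_{k\ge1}\frac{1-t^k}{1-q^k}\frac{p_k^+p_k^-}k\bigg),
\end{equation}
see \cite[Section 2.2]{BC14}.

\begin{definition}\label{def:constants}
Put
\[c_k^\pm=\frac{1-t^k}{1-q^k}\,p_k^\pm,\qquad \F(y)=\sum_{k\ge1}\big(c_k^+e^{ky}+c_k^-e^{-ky}\big)\]
for $\log\alpha_1^-<y<-\log\alpha_1^+$.
Let $\theta$ be the minimum point of $\F$, and set
\[f=\F(\theta),\qquad \sigma=\big(\F''(\theta)/2\big)^{1/3},\qquad d=1-\max\{\alpha_1^+e^\theta,\alpha_1^-e^{-\theta}\}.\]
\end{definition}

The numbers $f$ and $\sigma$ are the centering and the scale of $\lambda_1$.
The number $d\in(0,1]$ measures the distance between the critical point and the largest variables.
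All limits below are taken along a sequence of Macdonald measures in which $q$, $t$ and $\rho^\pm$ may vary.
We omit the index of the sequence.

\begin{theorem}\label{thm:main}
Assume that
\begin{equation}\label{cond}
\sigma d\to\infty,\qquad \sigma(1-t)\to\infty,\qquad \frac{\sigma(1-q)}{\log\sigma}\to\infty.
\end{equation}
Then for every $x\in\R$,
\[\P\left(\frac{\lambda_1-f}\sigma\le x\right)\to F_{\rm GUE}(x),\]
where $F_{\rm GUE}$ is the distribution function of the GUE Tracy--Widom law.
\end{theorem}

For fixed $(q,t)$, the only assumption is $\sigma d\to\infty$.
It cannot be omitted: already for $q=t$, a few large variables cause a transition of Baik--Ben Arous--P\'ech\'e type \cite{BBP05}.

\begin{corollary}\label{cor:examples}
The conclusion of Theorem~\ref{thm:main} holds in the following cases, in all of which $\gamma^\pm=0$.
\begin{enumerate}
\item The pair $(q,t)$ is fixed, $\rho^+$ consists of $N$ variables equal to $a$, and $\rho^-$ of $M$ variables equal to $b$. Here $a,b>0$ are fixed with $ab<1$, and $\min\{M,N\}\to\infty$.
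\item The pair $(q,t)$ is fixed, $\alpha_i^\pm=e^{-\varepsilon(i+(k-1)/2)}$ for $i\ge1$, and $k\to\infty$ with $k\varepsilon$ bounded.
\item The variables are as in the first case with $a=b$ and $M=N\to\infty$. Moreover $t=q^{\beta/2}$ for a fixed $\beta>0$, and $(1-q)N^{1/3}/\log N\to\infty$.
\end{enumerate}
\end{corollary}

The second case is the law of the $k$th diagonal slice of a random plane partition with Vuleti\'c's $(q,t)$-weights \cite{Vu09,Ah20}.
The third case shows that a small deformation of a discrete $\beta$-ensemble already has the edge law of index $2$, whatever the value of $\beta$.

The logarithm in \eqref{cond} is needed, as the next result shows.

\begin{theorem}\label{thm:sharp}
Let $t=0$, $\sigma d\to\infty$ and $\sigma(1-q)/\log\sigma\to\kappa\in(0,\infty)$.
Then for every $x\in\R$,
\[\P\left(\frac{\lambda_1-f}\sigma\le x\right)\to F_{\rm GUE}(x+1/\kappa).\]
\end{theorem}

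\begin{remark}
Nonnegative specializations can also have dual parameters \cite{Mat19}.
We do not treat them, because our proof of Lemma~\ref{lem:compare} does not extend to them.
We also make no claim about $\lambda_2,\lambda_3,\dots$, or about the necessity of the condition on $t$.
\end{remark}

\section{Critical point and scaling constants}\label{s:constants}

We have $(1-t)p_k^\pm\le c_k^\pm\le p_k^\pm/(1-q)$.
Hence $\F$ is finite and strictly convex on its interval, and it tends to infinity at both ends.
So $\theta$ is well defined.
Replacing $p_k^\pm$ by $e^{\pm k\theta}p_k^\pm$ changes neither the measure nor $f,\sigma,d$.
Except in the examples, we therefore assume from now on that
\[\theta=0,\qquad\text{so that}\qquad \alpha_i^\pm\le1-d.\]
The letters $c,C$ without indices denote positive absolute constants, unless stated otherwise.

Define finite positive measures on $[0,1-d]$ by
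\[m^\pm(\d b)=\frac{1-t}{1-q}\gamma^\pm\delta_0(\d b)+\sum_{i\ge1}\sum_{j\ge0}\mathbf 1\big(t\alpha_i^\pm q^j<b<\alpha_i^\pm q^j\big)\,\d b.\]
Then $c_k^\pm=k\int b^{k-1}m^\pm(\d b)$.
Consequently the function
\begin{equation}\label{defG}
G(W)=\sum_{k\ge1}\frac{c_k^+e^{kW}-c_k^-e^{-kW}}k
=\int\frac{e^W\,m^+(\d b)}{1-be^W}-\int\frac{e^{-W}\,m^-(\d b)}{1-be^{-W}}
\end{equation}
extends to a holomorphic, $2\pi\I$-periodic function outside the rays $\{s+2\pi\I k:s\in\R,\ |s|\ge d\}$, $k\in\Z$.
The exponent in our analysis is
\[S(W)=G(W)-G(0)-fW.\]
Since $G'=\F$, we have $S(0)=S'(0)=S''(0)=0$ and $S'''(0)=2\sigma^3$.

\begin{lemma}\label{lem:taylor}
We have $f\ge\sigma^3d^2/3$.
Moreover,
\begin{equation}\label{taylor}
\left|S(W)-\frac{\sigma^3W^3}3\right|\le\frac{C\sigma^3|W|^4}d\qquad\text{for }|W|\le d/2.
\end{equation}
\end{lemma}

\begin{proof}
With $m=m^++m^-$, summation of the series gives
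\[f=\int\frac{m(\d b)}{(1-b)^2},\qquad 2\sigma^3=\int\frac{1+4b+b^2}{(1-b)^4}\,m(\d b).\]
The first claim follows from $1-b\ge d$ and $1+4b+b^2\le6$.
On the support of $m$, we have $be^{d/2}\le e^{-(1-b)/2}\le1-(1-b)/3$.
Thus for $|W|\le d/2$,
\[|S^{(4)}(W)|\le\int\sum_{k\ge1}k^4b^{k-1}e^{kd/2}\,m(\d b)\le C\int\frac{m(\d b)}{(1-b)^5}\le\frac{C\sigma^3}d.\]
Taylor's formula gives \eqref{taylor}.
\end{proof}

In the first case of Corollary~\ref{cor:examples} with $M=N$ and $a=b$, symmetry gives $\theta=0$ and
\begin{equation}\label{explicit}
f=2N\sum_{k\ge1}\frac{1-t^k}{1-q^k}a^k,\qquad \sigma^3=N\sum_{k\ge1}k^2\frac{1-t^k}{1-q^k}a^k.
\end{equation}
For $q=t$, these are the constants $2Na/(1-a)$ and $Na(1+a)/(1-a)^3$ of geometric last passage percolation \cite{Jo00}.

\begin{proof}[Proof of Corollary~\ref{cor:examples}]
We check \eqref{cond}, and we write $A=1-d$.

In the first case, $A=\max\{ae^\theta,be^{-\theta}\}\ge\sqrt{ab}$.
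Hence
\[2\sigma^3\ge(1-t)\min\{M,N\}\sum_{j\ge1}j^2A^j\ge\frac{(1-t)\sqrt{ab}\,\min\{M,N\}}{d^3},\]
and $\sigma d\to\infty$.

In the second case, $\theta=0$, $A=e^{-\varepsilon(k+1)/2}$ and $p_j^\pm\ge A^j/(\varepsilon j)$.
So $\sigma^3\ge(1-t)A/(\varepsilon d^2)$.
Since $d\ge A\varepsilon k/2$, we get $(\sigma d)^3\ge(1-t)A^2k/2\to\infty$.

In the third case, $(1-t^j)/(1-q^j)$ lies between $1$ and $\beta/2$ for all $j$.
By \eqref{explicit}, $\sigma$ is of order $N^{1/3}$.
Also $d=1-a$, and $1-t$ is of the same order as $1-q$.
\end{proof}

\section{Finite size formula and proof of the main result}\label{s:finite}

Let $q>0$ and $L=\log(1/q)$.
For $n\in\Z$, consider the observable
\begin{equation}\label{defO}
\O_n(\lambda)=\prod_{j=1}^{\lambda_1}\frac{1+t^{\lambda_j'}q^{n+1/2-j}}{1+q^{n+1/2-j}}\in[0,1].
\end{equation}
For $t=0$, it is essentially the $q$-Laplace transform of $q^{-\lambda_1}$.
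The role of the factor $\pi/\sin$ in \cite{Ve15} is played by
\begin{equation}\label{defTheta}
\Theta(X)=\sum_{k\in\Z+1/2}\frac{e^{-kX}}{1+q^k},\qquad 0<\Re X<L.
\end{equation}

The following formula is a version of identities in \cite{BCGS16,Bo18}.
We include a proof, since we need it for signed Schur weights and with these contours.

\begin{theorem}\label{thm:finite}
Let $q>0$, $n\in\Z$ and $0<\delta_0<\min\{d,L/2\}$.
Then
\begin{equation}\label{fredholm}
\E\,\O_n=(-q^{n+1/2};q)_\infty\sum_{j\ge0}\frac{(-1)^j}{j!}T_j,
\end{equation}
where $T_0=1$ and
\begin{equation}\label{defT}
T_j=\frac1{(2\pi\I)^{2j}}\int\!\cdots\!\int\det\big[\Theta(Z_a-W_b)\big]_{a,b=1}^j
\prod_{a=1}^j\frac{e^{G(Z_a)-nZ_a}}{e^{G(W_a)-nW_a}}\,\frac{\d Z_a\,\d W_a}{2\sinh\frac{Z_a-W_a}2}.
\end{equation}
The variables $Z_a$ run upwards over $\delta_0+\I[-\pi,\pi]$, and the $W_a$ over $-\delta_0+\I[-\pi,\pi]$.
\end{theorem}

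\begin{proof}
\emph{Step 1: Passage to Schur functions.}
In this step $q,t,\zeta$ are indeterminates.
We use three facts from \cite[Sections VI.3--VI.5]{Ma95}.
The first is the Cauchy identity
\[\Pi_{q,t}(x;y):=\prod_{i,j}\frac{(tx_iy_j;q)_\infty}{(x_iy_j;q)_\infty}=\sum_\mu P_\mu(x)Q_\mu(y).\]
The second is that, in $r$ variables, $P_\mu$ is an eigenfunction with eigenvalue $\prod_{i=1}^r(1+uq^{\mu_i}t^{r-i})$ of
\[D(u)=\sum_{I\subset\{1,\dots,r\}}u^{|I|}t^{|I|(|I|-1)/2}\prod_{i\in I,\,j\notin I}\frac{tx_i-x_j}{x_i-x_j}\prod_{i\in I}\tau_i,\]
where $\tau_i$ replaces $x_i$ by $qx_i$.
The third is that the automorphism $\omega:p_k\mapsto(-1)^{k-1}\frac{1-t^k}{1-q^k}p_k$ sends $P_\mu(\cdot\,;t,q)$ to $Q_{\mu'}(\cdot\,;q,t)$ and $Q_\mu(\cdot\,;t,q)$ to $P_{\mu'}(\cdot\,;q,t)$.

The shift $\tau_i$ multiplies $\Pi_{q,t}$ by $\prod_j(1-x_iy_j)/(1-tx_iy_j)$.
Hence $\Pi_{q,t}^{-1}D(u)\Pi_{q,t}$ does not depend on $q$.
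Put $u=\zeta t^{-r}$, divide by $\prod_{i=1}^r(1+\zeta t^{-i})$ and let $r\to\infty$.
We find that the formal series
\[\Pi_{q,t}(x;y)^{-1}\sum_\mu\prod_{i:\,\mu_i>0}\frac{1+\zeta q^{\mu_i}t^{-i}}{1+\zeta t^{-i}}\,P_\mu(x)Q_\mu(y)\]
does not depend on $q$.
So it equals its value at $q=t$, where $P_\mu=Q_\mu=s_\mu$.

Now exchange the names of $q$ and $t$, apply $\omega$ in both sets of variables, and write $\lambda=\mu'$.
Specialize the power sums to $\epsilon^kp_k^\pm$ and take $\zeta=q^{n+1/2}$.
The result is the identity of formal power series in $\epsilon$
\begin{equation}\label{match}
\frac1{\Pi_\epsilon}\sum_\lambda\epsilon^{2|\lambda|}\O_n(\lambda)P_\lambda(\rho^+)Q_\lambda(\rho^-)
=\frac1{\widetilde\Pi_\epsilon}\sum_\lambda\epsilon^{2|\lambda|}\,\O_n(\lambda)\big|_{t=q}\,s_\lambda(c^+)s_\lambda(c^-).
\end{equation}
Here $s_\lambda(c^\pm)$ is the Schur function with power sums $c_k^\pm$, and $\Pi_\epsilon,\widetilde\Pi_\epsilon$ are the two sums with the observable replaced by $1$.
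No denominator in \eqref{match} vanishes for $0<q<1$ and $0\le t<1$.

\emph{Step 2: Determinantal structure.}
Write $\O_n|_{t=q}$ as a product over the boxes $(i,j)$ of $\lambda$, with factors $(1+\zeta q^{i-j})/(1+\zeta q^{i-j-1})$.
Telescoping along the rows gives
\[\O_n(\lambda)\big|_{t=q}=(-q^{n+1/2};q)_\infty\prod_{i\ge1}\big(1-h(\lambda_i-i+\tfrac12)\big),\qquad h(k)=\frac1{1+q^{k-n}}.\]
Let $G_\epsilon$ be the series \eqref{defG} with $c_k^\pm$ replaced by $\epsilon^kc_k^\pm$.
By Okounkov's theorem \cite{Ok01}, the correlation functions of the points $\lambda_i-i+\frac12$ under the Schur weights in \eqref{match} are the principal minors of
\[K_\epsilon(k,l)=\frac1{(2\pi\I)^2}\iint e^{G_\epsilon(Z)-G_\epsilon(W)}\frac{e^{-kZ+lW}}{2\sinh\frac{Z-W}2}\,\d Z\,\d W,\qquad k,l\in\Z+\tfrac12.\]
That theorem is an identity of formal series, so it needs no positivity.

The kernel is holomorphic in a disc $|\epsilon|<1+\eta$ with $\eta>0$.
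There it is bounded by a constant times $e^{-\delta_0(k+l)}$.
Since $\sum_kh(k)e^{-2\delta_0k}<\infty$, Hadamard's inequality shows that the series
\begin{equation}\label{series}
\sum_{j\ge0}\frac{(-1)^j}{j!}\sum_{k_1,\dots,k_j}\prod_{a=1}^jh(k_a)\det\big[K_\epsilon(k_a,k_b)\big]_{a,b=1}^j
\end{equation}
converges uniformly in the disc.
Each Taylor coefficient in \eqref{match} involves finitely many $\lambda$.
For each of them the product $\prod_i(1-h)$ expands absolutely.
Thus the right-hand side of \eqref{match} is the Taylor series of \eqref{series} multiplied by $(-q^{n+1/2};q)_\infty$.

The left-hand side of \eqref{match} is also holomorphic in a disc of radius larger than $1$, because $0\le\O_n\le1$ and $\alpha_1^+\alpha_1^-<1$.
We may therefore set $\epsilon=1$.
Finally, we sum over $k_1,\dots,k_j$ inside the integrals, using $\sum_kh(k)e^{-kX}=e^{-nX}\Theta(X)$.
This gives \eqref{defT}.
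\end{proof}

The analytic part of the paper is the proof of the next theorem.

\begin{theorem}\label{thm:conv}
Assume that $q>0$, $\sigma d\to\infty$ and $\sigma L\ge\kappa_0\log\sigma$ for a fixed $\kappa_0>0$.
Let $n=\lfloor f+\sigma x\rfloor$ with a fixed $x\in\R$.
Then $\E\,\O_n\to F_{\rm GUE}(x)$.
\end{theorem}

Lemma~\ref{lem:taylor} gives $f/\sigma\ge(\sigma d)^2/3$.
In particular, $n/\sigma\to\infty$ in this setting.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The weights \eqref{defMM} and the constants $f,\sigma,d$ are continuous in $q$ at $q=0$.
So any term of the sequence with $q=0$ can be replaced by one with a sufficiently small $q>0$.
As $L\ge1-q$, Theorem~\ref{thm:conv} then applies.

Let $r\ge1$ be an integer.
If $\lambda_1\le n-r$, then $\O_n\ge1-q^r/(1-q)$.
If $\lambda_1\ge n+r$, then the factors of \eqref{defO} with $n<j\le n+r$ are at most $(1+t)/2$.
Hence
\[\left(1-\frac{q^r}{1-q}\right)\P(\lambda_1\le n-r)\le\E\,\O_n\le\P(\lambda_1<n+r)+e^{-(1-t)r/2}.\]
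Take $r=\lceil\eta\sigma\rceil$ with a fixed $\eta>0$.
By \eqref{cond}, $(1-t)r\to\infty$, and eventually $q^r/(1-q)\le\sigma e^{-\eta\sigma(1-q)}\to0$.
Therefore
\[\limsup\P(\lambda_1\le n-r)\le F_{\rm GUE}(x)\le\liminf\P(\lambda_1<n+r).\]
The theorem follows, since $x$ and $\eta$ are arbitrary and $F_{\rm GUE}$ is continuous.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
For $t=0$, the observable $\O_n$ is a decreasing function of $\lambda_1$ alone.
At $\lambda_1=n-r$ with $r=\lfloor a\sigma\rfloor$ and a fixed $a>0$, we have
\[-\log\O_n=\sum_{k=r}^{n-1}\log(1+q^{k+1/2})=\sigma^{1-a\kappa+o(1)}.\]
Indeed, $q^r=\sigma^{-a\kappa+o(1)}$, $1-q=\sigma^{-1+o(1)}$ and $q^{n-r}\to0$.
So this value of $\O_n$ tends to $1$ if $a>1/\kappa$, and to $0$ if $a<1/\kappa$.
By Theorem~\ref{thm:conv}, we obtain $\limsup\P(\lambda_1\le n-a\sigma)\le F_{\rm GUE}(x)$ in the first case and $\liminf\P(\lambda_1\le n-a\sigma)\ge F_{\rm GUE}(x)$ in the second.
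Continuity of $F_{\rm GUE}$ finishes the proof.
\end{proof}

\section{Asymptotic analysis}\label{s:analysis}

The assumptions of Theorem~\ref{thm:conv} are in force in this section and in Section~\ref{s:prop}.
They imply $\sigma\to\infty$ and $\sigma L\to\infty$.
Statements about a single measure refer to all sufficiently late terms of the sequence.
Put
\[\xi=\frac{n-f}\sigma,\qquad S_\xi(W)=S(W)-\xi\sigma W.\]
Then $\xi\to x$, and the exponential factors in \eqref{defT} are $e^{S_\xi(Z_a)-S_\xi(W_a)}$.

Proposition~\ref{prop:steep} below, applied with $\Xi=|x|+1$, provides a function $v$ on $[-\pi,\pi]$.
Its graph follows a level line of $\Re S_\xi$.
The contours are placed on the two sides of this graph:
\begin{equation}\label{defC}
\C^\pm=\{v(\phi)\pm\delta(\phi)+\I\phi:|\phi|\le\pi\},\qquad
\delta(\phi)=\frac1\sigma+\min\left\{\frac{|\phi|}{24},\frac L8\right\}.
\end{equation}
After rescaling by $\sigma$, they will converge to
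\[\V^\pm=\{\pm(1+|y|/24)+\I y:y\in\R\}.\]
All contours are oriented upwards.

\begin{proposition}\label{prop:deform}
The value of $T_j$ does not change if the $Z_a$ run over $\C^+$ and the $W_a$ over $\C^-$.
For $Z\in\C^+$ and $W\in\C^-$,
\[|\Theta(Z-W)|+\left|\sinh\frac{Z-W}2\right|^{-1}\le C\sigma.\]
\end{proposition}

\begin{proposition}\label{prop:local}
The quantities $\sigma\int_{\C^\pm}|e^{\pm S_\xi(W)}|\,|\d W|$ are bounded along the sequence, and
\[\lim_{R\to\infty}\limsup\ \sigma\int_{\C^\pm\cap\{|\Im W|>R/\sigma\}}|e^{\pm S_\xi(W)}|\,|\d W|=0.\]
\end{proposition}

\begin{proposition}\label{prop:limit}
There is a constant $B$, depending only on the sequence and on $x$, such that $|T_j|\le B^jj^{j/2}$.
For each $j$, $T_j$ converges to
\[T_j^{\Ai}=\frac1{(2\pi\I)^{2j}}\int_{(\V^+)^j}\int_{(\V^-)^j}\det\left[\frac1{z_a-w_b}\right]_{a,b=1}^j\prod_{a=1}^j\frac{e^{z_a^3/3-xz_a}}{e^{w_a^3/3-xw_a}}\,\frac{\d w_a\,\d z_a}{z_a-w_a}.\]
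\end{proposition}

\begin{proposition}\label{prop:airy}
We have $\sum_{j\ge0}(-1)^jT_j^{\Ai}/j!=F_{\rm GUE}(x)$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:conv}]
By Propositions~\ref{prop:limit} and~\ref{prop:airy} and dominated convergence, the sum in \eqref{fredholm} tends to $F_{\rm GUE}(x)$.
The prefactor lies between $1$ and $\exp(q^n/(1-q))$.
Here $1/(1-q)\le1+1/L\le2\sigma$ and $q^n\le\sigma^{-\kappa_0n/\sigma}$.
As $n/\sigma\to\infty$, the prefactor tends to $1$.
\end{proof}

\section{Steep descent contours}\label{s:steep}

This section uses only the representation \eqref{defG}, the vanishing of $S$ to third order at $0$, and Lemma~\ref{lem:taylor}.
In particular, no constant depends on $q$, $t$ or $\rho^\pm$.

\begin{proposition}\label{prop:steep}
For each $\Xi\ge1$ there is a $K\ge24$ with the following property.
If $\sigma d\ge K$ and $|\xi|\le\Xi$, then there is an even function $v$ on $[-\pi,\pi]$ with $v(0)=0$ and Lipschitz constant at most $119$, such that
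\begin{equation}\label{descent}
\pm\Re S_\xi\big(v(\phi)\pm h+\I\phi\big)\le-c\,h\,\sigma^3\min\{|\phi|,d\}^2
\end{equation}
whenever $K/\sigma\le|\phi|\le\pi$ and $0\le h\le|\phi|/12$.

Along a sequence with $\sigma d\to\infty$ and $\xi\to x$, we have $\sigma v(y/\sigma)\to0$ and $v'(y/\sigma)\to0$ for every real $y\ne0,\pm K$.
\end{proposition}

The proof rests on two inequalities.
Both are obtained term by term from \eqref{defG}.

\begin{lemma}\label{lem:compare}
Let $W=s+\I\phi$ with $s\in\R$ and $0<\phi\le\pi$.
Then $S(W)\ne0$, and
\begin{align}
\Re S'(W)&\le\frac{\Im S(W)}\phi,\label{ineq1}\\
|S'(W)|&\le\frac{6\,|S(W)|}\phi.\label{ineq2}
\end{align}
\end{lemma}

\begin{proof}
Let $\hat g(b,\phi)=\sin\phi/(1+b^2-2b\cos\phi)$, which is $g(b,\phi)/b$ in the notation of \eqref{defg}.
By \eqref{defG}, for $0<\phi<2\pi$,
\begin{equation}\label{ImS}
\Im S(s+\I\phi)=\sum_\pm e^{\pm s}\int\hat g(be^{\pm s},\phi)\,m^\pm(\d b)-f\phi.
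\end{equation}
For $b\ge0$ and $0<\phi\le\pi$, write $D=1+b^2-2b\cos\phi>0$.
Since $\phi\cos\phi\le\sin\phi$,
\[\partial_\phi\hat g(b,\phi)=\frac{\cos\phi}D-\frac{2b\sin^2\phi}{D^2}\le\frac{\hat g(b,\phi)}\phi.\]
The term $-f\phi$ satisfies the same relation with equality.
As $\Re S'=\partial_\phi\Im S$, this proves \eqref{ineq1}.

For \eqref{ineq2}, we use the critical point equations to give all terms the same sign.
Put $z=\coth(W/2)$.
For $0<\phi<\pi$, and also for small $W\ne0$, we have
\[\pm\left(\frac{e^{\pm W}}{1-be^{\pm W}}-\frac1{1-b}\right)=\frac2{(1-b)^2}\,\frac1{z\mp\frac{1+b}{1-b}},\qquad W=\int_{-1}^1\frac{\d a}{z-a}.\]
Therefore
\[S(W)=\int\frac{\mu(\d a)}{z-a}\]
with a compactly supported signed measure $\mu$.
This measure is nonnegative on $\{|a|\ge1\}$, and it equals $-f\,\d a$ on $(-1,1)$.
As $W\to0$, we have $z\sim2/W$ and $S(W)=O(W^3)$.
Hence $\int\mu(\d a)=\int a\,\mu(\d a)=0$.
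It follows that $\int(z+a)\,\mu(\d a)=0$, and so
\[\frac{S(W)}{\sinh^2(W/2)}=(z^2-1)S(W)=\int\frac{(a^2-1)\,\mu(\d a)}{z-a}.\]
The measure $(a^2-1)\mu$ is nonnegative and not zero.

For $0<\phi<\pi$, we have $\Im z<0$.
Thus the last integral lies in the open upper half-plane, and so does $\sinh(W/2)$.
In this strip, $S$ therefore has no zeros, and it has a continuous argument with values in $(0,3\pi)$.
For $\pi\le\phi<2\pi$, formula \eqref{ImS} gives $\Im S<0$.
By continuity, the argument stays in $(\pi,2\pi)$ there.

So $\arg S$ is harmonic in the strip $0<\Im W<2\pi$, and $|\arg S-3\pi/2|\le3\pi/2$.
A harmonic function bounded by $M$ on a disc of radius $r$ has gradient at most $4M/(\pi r)$ at the centre.
For $0<\phi\le\pi$, we can take $r=\phi$.
This gives $|S'/S|=|\nabla\arg S|\le6/\phi$.
\end{proof}

\begin{lemma}\label{lem:level}
There is a function $u$ on $(0,\pi]$ with $|u(\phi)|\le6\phi$ such that
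\[S(u(\phi)+\I\phi)=-\I\phi\,\Lambda(\phi),\qquad\text{where}\quad\Lambda(\phi)\ge c_0\,\sigma^3\min\{\phi,d\}^2.\]
Here $c_0\in(0,1]$ is an absolute constant.
Moreover, if $|s-u(\phi)|\le\phi/6$, then
\begin{equation}\label{nearby}
\Re S'(s+\I\phi)\le-\Lambda(\phi)/6,\qquad |S'(s+\I\phi)|\le17\,\Lambda(\phi).
\end{equation}
\end{lemma}

\begin{proof}
Let $\Gamma$ be the set of points with $0<\Im W\le\pi$ at which $S(W)\in-\I(0,\infty)$.
Since $S$ has a zero of order three at $0$ with $S'''(0)>0$, the set $\Gamma$ contains an arc which leaves $0$ vertically.
At every point of $\Gamma$, Lemma~\ref{lem:compare} gives
\[\Re S'\le-|S|/\phi<0,\qquad |S'|\le6|S|/\phi.\]
By the implicit function theorem, the arc is a graph $s=u(\phi)$ with $u'=\Im S'/\Re S'$, so $|u'|\le6$.
If the graph is defined up to a height $\phi_1\le\pi$, then it has a limit point at that height.
This point belongs to $\Gamma$, because $S$ does not vanish there.
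Hence the graph extends to all of $(0,\pi]$.

Along the graph, $|S|=-\Im S$, and
\[\frac{\d}{\d\phi}|S|=-u'\,\Im S'-\Re S'=\frac{|S'|^2}{-\Re S'}\ge-\Re S'\ge\frac{|S|}\phi.\]
Thus $\Lambda=|S|/\phi$ is nondecreasing.
On the graph, $\phi\le|W|\le7\phi$.
So \eqref{taylor} gives $\Lambda(\phi)\ge\sigma^3\phi^2/6$ for $\phi\le cd$.
The lower bound for all $\phi$ follows by monotonicity.

Finally, let $|s-u(\phi)|\le\phi/6$.
By \eqref{ineq2}, the values of $\log S$ at $s+\I\phi$ and at $u(\phi)+\I\phi$ differ by at most $1$.
Hence at $s+\I\phi$,
\[|S|\le e\,\phi\Lambda(\phi),\qquad -\Im S\ge e^{-1}\cos(1)\,\phi\Lambda(\phi)\ge\phi\Lambda(\phi)/6.\]
Now \eqref{nearby} follows from \eqref{ineq1} and \eqref{ineq2}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:steep}]
Choose $K\ge24$ with $c_0K^2\ge504\,\Xi$.
Let $K/\sigma\le\phi\le\pi$.
Since $d\ge K/\sigma$, Lemma~\ref{lem:level} gives $|\xi|\sigma\le\Lambda(\phi)/504$.
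By \eqref{nearby},
\begin{equation}\label{slope}
\Re S_\xi'(s+\I\phi)\le-\Lambda(\phi)/7\qquad\text{for }|s-u(\phi)|\le\phi/6.
\end{equation}
At the midpoint of this segment,
\[|\Re S_\xi(u(\phi)+\I\phi)|=|\xi|\sigma|u(\phi)|\le\phi\Lambda(\phi)/84.\]
Therefore $\Re S_\xi$ has exactly one zero $v(\phi)+\I\phi$ on the segment, and $|v(\phi)-u(\phi)|\le\phi/12$.
The implicit function theorem gives
\[v'=\frac{\Im S'}{\Re S_\xi'},\qquad |v'|\le17\cdot7=119.\]
Define $v$ on $[0,K/\sigma]$ by linear interpolation with $v(0)=0$.
Its slope there is less than $7$ in absolute value.
Extend $v$ evenly.

For $h\le\phi/12$, the points $v(\phi)\pm h$ remain in the segment.
Integrating \eqref{slope} gives \eqref{descent} for $\phi>0$.
The case $\phi<0$ follows from $S_\xi(\overline W)=\overline{S_\xi(W)}$.

It remains to find the scaling limit.
By \eqref{taylor},
\begin{equation}\label{cubic}
S(w/\sigma)\to w^3/3
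\end{equation}
locally uniformly in $w\in\mathbb C$, together with the derivatives.
Fix $y\ge K$.
The points $\sigma u(y/\sigma)+\I y$ are bounded, and each of their limit points $w$ satisfies $w^3\in-\I[0,\infty)$.
Since $\Im w>0$, this forces $w=\I y$.
Hence any limit point $s$ of $\sigma v(y/\sigma)$ satisfies $|s|\le y/12$ and
\[0=\Re\big((s+\I y)^3/3-x(s+\I y)\big)=s\,(s^2/3-y^2-x).\]
As $y^2\ge504|x|$, we get $s=0$.
For $y>K$, the formula for $v'$ now shows that $v'(y/\sigma)$ tends to $\Im((\I y)^2)/(-y^2-x)=0$.
The remaining values of $y$ are covered by linearity and symmetry.
\end{proof}

\section{Proofs of propositions}\label{s:prop}

\begin{proof}[Proof of Proposition~\ref{prop:deform}]
\emph{Step 1: The function $\Theta$.}
Combining the terms $k$ and $-k$ in \eqref{defTheta}, we get
\[\Theta(X)=\sum_{k>0}\frac{e^{-kX}+q^ke^{kX}}{1+q^k}=\frac1{2\sinh(X/2)}+\sum_{k>0}\frac{q^k}{1+q^k}\big(e^{kX}-e^{-kX}\big),\]
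where $k$ runs over the positive half-integers.
The first expression shows that $\Theta(L-X)=\Theta(X)$.
The second one continues $\Theta$ to an odd meromorphic function on $|\Re X|<L$.
Hence $\Theta$ extends to the whole plane with
\[\Theta(X+L)=\Theta(X+2\pi\I)=-\Theta(X),\]
and its poles form the lattice $\mathcal L=L\Z+2\pi\I\Z$.
The second expression also gives
\begin{equation}\label{Thetabound}
\left|\Theta(X)-\frac1{2\sinh(X/2)}\right|\le\frac1{\sinh(L/4)}\le\frac4L\qquad\text{for }|\Re X|\le L/2.
\end{equation}
Since $|\sinh(X/2)|\ge c\operatorname{dist}(X,2\pi\I\Z)$, we conclude that for all $X$,
\begin{equation}\label{distbound}
|\Theta(X)|+|\sinh(X/2)|^{-1}\le\frac C{\operatorname{dist}(X,\mathcal L)}+\frac4L.
\end{equation}

\emph{Step 2: Contour deformation.}
We may assume $\sigma L\ge8$ and $\sigma d>1$.
Take $\delta_0=1/\sigma$ in Theorem~\ref{thm:finite}.
For $\tau\in[0,1]$, let $\C_\tau^\pm$ be defined by \eqref{defC} with $v$ replaced by $\tau v$ and $\delta$ replaced by $\delta_\tau=(1-\tau)/\sigma+\tau\delta$.
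These are closed curves on the cylinder $\mathbb C/2\pi\I\Z$, and they interpolate between the original contours and $\C^\pm$.
They meet the real axis only at $\pm1/\sigma$, so they avoid the singularities of $G$.

Let $Z\in\C_\tau^+$ and $W\in\C_\tau^-$, and let $h$ be the distance of $\Im(Z-W)$ from $2\pi\Z$.
The Lipschitz bounds give
\[|\Re(Z-W)-2\delta_\tau(\Im Z)|\le120\,h.\]
We have $2/\sigma\le2\delta_\tau\le L/2$, so $2\delta_\tau$ is at distance at least $2/\sigma$ from $L\Z$.
Therefore
\[\operatorname{dist}(Z-W,\mathcal L)\ge\max\left\{h,\frac2\sigma-120\,h\right\}\ge\frac2{121\,\sigma}.\]

The integrand of \eqref{defT} is $2\pi\I$-periodic in each variable, since the determinant and the hyperbolic sine both change sign.
We have just seen that it has no singularities on the product of the contours, for any $\tau$.
By Cauchy's theorem, the integral does not depend on $\tau$.
The asserted bound follows from \eqref{distbound}.
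\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
Fix $R\ge K$ and assume that $\sigma d\ge R$.
The part of $\C^\pm$ with $|\phi|\le R/\sigma$ has length at most $CR/\sigma$, and it lies within distance $CR/\sigma$ of $0$.
By \eqref{cubic}, $S_\xi$ stays bounded there.
So the contribution of this part is bounded.

For $|\phi|\ge R/\sigma$, we have $\min\{|\phi|,L\}/24\le\delta(\phi)\le|\phi|/12$.
Hence \eqref{descent} gives
\[\pm\Re S_\xi\le-cR^2\sigma\min\{|\phi|,L\}\qquad\text{on }\C^\pm.\]
The contribution of this part is at most
\[C\int_R^\infty e^{-cR^2y}\,\d y+C\sigma e^{-cR^2\sigma L}\le Ce^{-cR^3}+C\sigma^{1-c\kappa_0R^2}.\]
The last term tends to $0$ along the sequence as soon as $c\kappa_0R^2>1$.
Both claims follow.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:limit}]
By Proposition~\ref{prop:deform} and Hadamard's inequality, the integrand of $T_j$ on the contours $\C^\pm$ is bounded by
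\[j^{j/2}(C\sigma)^{2j}\prod_{a=1}^j\big|e^{S_\xi(Z_a)}\big|\,\big|e^{-S_\xi(W_a)}\big|.\]
Proposition~\ref{prop:local} then gives $|T_j|\le B^jj^{j/2}$.
It also allows us to restrict all variables to imaginary parts of modulus at most $R/\sigma$, with an error whose limit superior tends to $0$ as $R\to\infty$.

In the restricted integral, substitute $Z_a=z_a/\sigma$ and $W_a=w_a/\sigma$, and parametrize the contours by the imaginary part.
By Proposition~\ref{prop:steep} and $\sigma L\to\infty$, the parametrizations converge to those of $\V^\pm$.
Their derivatives are bounded and converge almost everywhere.
By \eqref{cubic} and \eqref{Thetabound},
\[S_\xi(w/\sigma)\to\frac{w^3}3-xw,\qquad
\frac1\sigma\Theta\left(\frac{z-w}\sigma\right)\to\frac1{z-w},\qquad
2\sigma\sinh\frac{z-w}{2\sigma}\to z-w.\]
By bounded convergence, the restricted integral tends to the corresponding restriction of $T_j^{\Ai}$.
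The integral $T_j^{\Ai}$ converges absolutely, because $\Re(z-w)\ge2$ and the exponentials have cubic decay on $\V^\pm$.
It remains to let $R\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:airy}]
The Airy function has the representations
\[\Ai(y)=\frac1{2\pi\I}\int_{\V^+}e^{z^3/3-yz}\,\d z=\frac1{2\pi\I}\int_{\V^-}e^{-w^3/3+yw}\,\d w.\]
Since $\Re(z-w)\ge2$, the Airy kernel is
\[K_{\Ai}(y,y')=\int_0^\infty\Ai(y+r)\Ai(y'+r)\,\d r=\frac1{(2\pi\I)^2}\int_{\V^+}\int_{\V^-}\frac{e^{z^3/3-yz}}{e^{w^3/3-y'w}}\,\frac{\d w\,\d z}{z-w}.\]
Insert this into $\det[K_{\Ai}(y_a,y_b)]_{a,b=1}^j$ and integrate over $(x,\infty)^j$, using
\[\int_x^\infty e^{-y(z-w)}\,\d y=\frac{e^{-x(z-w)}}{z-w}.\]
The result is $T_j^{\Ai}$.
Hence the series in the proposition is the Fredholm expansion of $\det(1-K_{\Ai})_{L^2(x,\infty)}$, which equals $F_{\rm GUE}(x)$ \cite{TW94}.
\end{proof}

\end{document}
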